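\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\bK}{\mathbf{K}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\LS}{\operatorname{LS}}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill\dag\par\medskip}

\title{Downward Categoricity and Amalgamation in AECs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Morley's theorem says two things about a countable first order theory: its categoricity is eventually decided, and it is decided at a cardinal one can name. For abstract elementary classes (AECs) these are separate problems. A threshold may exist because there are only set many classes to consider, or because a large cardinal restores compactness. In neither case do we learn much about its size. Baldwin and Boney \cite{BB} found a strongly compact threshold for amalgamation, and they drew attention to the distance between such bounds and the known examples, for categoricity as well as amalgamation. They asked whether upper bounds can be calculated in ZFC, whether categoricity helps, and (following Vasey) whether amalgamation can be transferred downward. This paper gives positive answers for eventually categorical classes.

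Write $h(\lambda)=\beth_{(2^\lambda)^+}$. Shelah conjectured that an AEC with L\"owenheim-Skolem number $\lambda$ which is categorical in one cardinal $\geq h(\lambda)$ is categorical in all of them. Downward transfers to a concrete cardinal have required structural hypotheses. Shelah \cite{Sh394} assumed amalgamation and categoricity in a large successor. Vasey treated universal classes \cite{Vuniv} and, under the weak generalized continuum hypothesis, classes with amalgamation \cite{Vspec}. For arbitrary AECs, the transfers of Boney \cite{Boney} and of Shelah and Vasey \cite{SV} begin above a strongly compact cardinal.

Two recent preprints change the picture. The first \cite{OA1} proves in ZFC that a threshold exists for each $\lambda$. The second \cite{OA2} shows that the conjectured value can fail: under CH there is an AEC with $\lambda=\aleph_0$ that is categorical in all sufficiently large cardinals but not in $h(\aleph_0)$. This raises the question of how late categoricity can begin. Our main result is a bound in ZFC.

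\begin{theorem}\label{main}
Let $\bK$ be an AEC and let $\kappa^*$ be the least cardinal above $\LS(\bK)$ with $\beth_{\kappa^*}=\kappa^*$. If $\bK$ is categorical in all sufficiently large cardinals, then
\begin{enumerate}
\item $\bK$ is categorical in every cardinal $\geq\kappa^*$; and
\item $\bK_{\geq\kappa^*}$ has disjoint amalgamation, joint embedding, and no maximal models.
\end{enumerate}
\end{theorem}

No amalgamation, tameness, cardinal arithmetic or large cardinal is assumed. The cardinal $\kappa^*$ is the supremum of $\lambda,h(\lambda),h(h(\lambda)),\dots$, and by \cite{OA2} one cannot prove the theorem with $h(\lambda)$ in its place.

The theorem of \cite{OA1} states that for each $\lambda$ there is a cardinal $\Lambda(\lambda)$ such that an AEC with $\LS(\bK)\leq\lambda$ which is categorical in one cardinal $\geq\Lambda(\lambda)$ is categorical in all of them. We use it only for the following immediate consequence.

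\begin{cor}\label{maincor}
If $\bK$ is categorical in a single cardinal $\geq\Lambda(\LS(\bK))$, then both conclusions of Theorem~\ref{main} hold.
\end{cor}

Several ideas in the proof are Shelah's. Lemma~\ref{ec} and the use of beth fixed points of countable cofinality come from \cite[Chapter IV]{Shbook}; see also \cite{BV}. Increasing chains of blueprints appear in \cite{Sh394}. Building models from finite-dimensional systems is the method of excellence \cite{Sh87,SV}. Our use of a minimal type with no Vaughtian pairs follows Baldwin and Lachlan \cite{BL}.

The difficulty is that, without amalgamation, a union of elementary maps need not be elementary. Section~\ref{sem} shows that an embedding does preserve the types of tuples much smaller than its domain. In Section~\ref{syn} we therefore carry out a transfinite construction on blueprints, so that arbitrarily large domains are present at every limit stage. Section~\ref{sys} uses this to obtain prime models over finite systems, and proves the theorem at any fixed point of countable cofinality whose models are saturated. Section~\ref{down} shows that the first fixed point is such a cardinal. We close with what remains of the gap.

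\subsection{Preliminaries}

See \cite{Baldwin} for background. Throughout, $\lambda=\LS(\bK)\geq|\tau(\bK)|$, and $\nu,\theta,\sigma,\rho$ denote cardinals $\geq\lambda$. \emph{Embedding} means $\bK$-embedding. A $\nu$-tuple has at most $\nu$ entries, and we identify sets with enumerations of them. A \emph{fixed point} is a cardinal $\kappa=\beth_\kappa>\lambda$. If $\nu<\kappa$, then $h(\nu)<\kappa$.

A \emph{$\sigma$-blueprint} $T$ is an Ehrenfeucht-Mostowski blueprint in a vocabulary of size $\sigma$ such that, writing $T(X)$ for the $\tau(\bK)$-reduct of the model with skeleton $X$, we have $T(X)\in\bK$, $|T(X)|=|X|+\sigma$, and $T(X)\prec T(Y)$ for $X\subseteq Y$. A \emph{support} of a tuple $a$ is a set $u$ with $a\subseteq T(u)$. Write $T\leq T'$ if $T'$ extends $T$ and $T(X)\prec T'(X)$ for all $X$. The union of a $\leq$-chain is a blueprint that bounds the chain.

\begin{fact}\label{morley}
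\begin{enumerate}
\item (Shelah's presentation theorem) Every $M\in\bK$ has an expansion by $\lambda$ functions, all of whose substructures are strong submodels of $M$.
\item (Morley's method \cite{Morley}) Let $\mathfrak A$ have a vocabulary of size $\leq\sigma$, and let $U\subseteq\mathfrak A$ be a linearly ordered set of size $h(\sigma)$. There is an Ehrenfeucht-Mostowski blueprint $\Phi$ such that, for every $n<\omega$ and $\theta<h(\sigma)$, some $U'\subseteq U$ of size $\theta$ has all its increasing $n$-tuples of the quantifier-free type prescribed by $\Phi$.
\end{enumerate}
\end{fact}

We always combine these in the same way. Take a diagram of at most $\sigma$ models and embeddings, with $\sigma$ named elements. Make it into one structure, with a predicate and the functions from (1) for each model, and apply (2). Each linear order then gives a diagram of the same shape. It is a directed union of pieces, each isomorphic over the named elements to a diagram of strong submodels of the original models. We call this \emph{stretching the diagram along $U$}. If one of the models is $G(I)$ for a blueprint $G$ of size $\leq\sigma$, we include its Skolem functions, its ordered skeleton, and functions choosing finite supports. The stretched model then has the form $G(I^*)$.

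\section{Semantic arguments}\label{sem}

From now on $\bK$ is categorical in every cardinal $\geq\mu_0$. Fix a $\lambda$-blueprint $F$, let $\II$ be the ordered class of surreal numbers, and set $\CC=F(\II)$. Every linear order extending a subset of $\II$ embeds in $\II$ over that subset. Every model of size $\geq\mu_0$ embeds in $\CC$. Submodels and tuples in $\CC$ are always sets.

\subsection{Types}

\begin{definition}
For tuples in $\CC$, write $a\equiv b$ if every $N\prec\CC$ containing $a$ has an embedding into $\CC$ taking $a$ to $b$. Write $a\equiv_Cb$ for $aC\equiv bC$.
\end{definition}

An isomorphism between two subsets of $\II$ extends to any larger subset. So two tuples are equivalent if they have the same \emph{pattern}: their entries are given by the same terms, with the arguments in the same relative order.

\begin{lemma}\label{ec}
Let $\rho=\rho^\nu\geq\mu_0$, let $M\prec N$ have size $\rho$, and let $a$ be a $\nu$-tuple from $M$. Then some embedding of $N$ into $M$ fixes $a$.
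\end{lemma}

\begin{pf}
By categoricity there is a continuous chain $\langle M_\alpha:\alpha<\rho^+\rangle$ with isomorphisms $j_\alpha:(N,M)\cong(M_{\alpha+1},M_\alpha)$. If $\delta$ has cofinality $\nu^+$, then $j_\delta(a)\subseteq M_\beta$ for some $\beta<\delta$. Fodor's lemma and $\rho^\nu=\rho$ give $\delta<\delta'$ with $j_\delta(a)=j_{\delta'}(a)$. Take $j_{\delta'}^{-1}j_\delta$.
\end{pf}

\begin{lemma}\label{inv}
If $|M|\geq h(\nu)$ and $f_0,f_1:M\to\CC$ are embeddings, then $f_0(a)\equiv f_1(a)$ for every $\nu$-tuple $a$ from $M$.
\end{lemma}

\begin{pf}
Let $f_0(a)\subseteq N\prec\CC$ and choose $\rho=\rho^\nu\geq\mu_0+|N|$. Take $F(I)$ containing both images. Stretch this diagram along $M$, naming $a$ and supports of its images, and embed the resulting order in $\II$ over these supports. We get $M'\supseteq a$ of size $\rho$ and embeddings $f'_i:M'\to\CC$ with $f_i'(a)=f_i(a)$. Apply Lemma~\ref{ec} to $f_0'M'$ and a model of size $\rho$ containing $N\cup f'_0M'$. This gives $g:N\to f_0'M'$ fixing $f_0(a)$, and $f_1'(f_0')^{-1}g$ is the required embedding.
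\end{pf}

It follows that $\equiv$ is an equivalence relation with the \emph{extension property}: if $a\equiv b$ and $c$ is any tuple, then $ac\equiv bd$ for some $d$. For both symmetry and extension, apply the lemma to an embedding of a sufficiently large model. We call the equivalence classes \emph{types}.

Types also make sense outside $\CC$. Let $a$ be a $\nu$-tuple in a model $N$ of size $\geq h(h(\nu))$, and choose $M\prec N$ of size $h(\nu)$ containing it. Stretching $N$ with $M$ named gives arbitrarily large extensions of $M$, so there is an embedding $f:M\to\CC$. Define $\tp(a)$ to be the type of $f(a)$. By Lemma~\ref{inv}, this does not depend on $f$ or $M$. Thus
\begin{quote}
$(*)$ the type of a $\nu$-tuple $a$ is determined by the isomorphism type of $(M,a)$, for any strong submodel $M$ of size $\geq h(\nu)$ containing it.
\end{quote}
In particular, embeddings preserve types wherever these are defined. Types in $T(X)$, for a blueprint $T$, are computed in $T(Y)$ for large $Y\supseteq X$. They too are determined by patterns.

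A map is \emph{elementary} if it preserves the type of its domain, and \emph{$\kappa$-elementary} if its restrictions to sets of size $<\kappa$ are elementary. An elementary map whose domain is a strong submodel is an embedding, by the definition of $\equiv$ and coherence.

If $\kappa$ is a fixed point and $|N|\geq\kappa$, then all tuples of size $<\kappa$ from $N$ have types. Moreover, an elementary map from such a tuple into $\CC$ extends to any larger such tuple. We use this to move subsets of $N$ into $\CC$ without comment.

\begin{definition}
Let $\kappa$ be a fixed point. A model $N$ of size $\geq\kappa$ is \emph{$\kappa$-saturated} if, whenever $C\subseteq N$ and $b\subseteq\CC$ have size $<\kappa$, every elementary map $C\to\CC$ extends to an elementary map from a subset of $N$ with $b$ in its range. We call $\kappa$ \emph{good} if it has cofinality $\omega$ and all models of size $\geq\kappa$ are $\kappa$-saturated.
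\end{definition}

If $\kappa$ is good, an elementary map of size $<\kappa$ between two models of size $\kappa$ extends to an isomorphism, by a back and forth of length $\omega$.

\begin{lemma}\label{largegood}
Every fixed point $\kappa>\mu_0$ of cofinality $\omega$ is good.
\end{lemma}

\begin{pf}
Let $|C|,|b|\leq\nu<\kappa$. Choose $\rho=\rho^\nu$ with $\mu_0+h(\nu)\leq\rho<\kappa$, and $M\prec N$ of size $\rho$ containing $C$. Extend the given map to $M$, and so assume $M\prec\CC$. By Lemma~\ref{ec}, a model of size $\rho$ containing $M\cup b$ embeds in $M$ over $C$. By Lemma~\ref{inv}, this embedding preserves the type of $bC$.
\end{pf}

Consequently $G(\II)$ realizes all types and has the extension property, for every blueprint $G$. It may be used in place of $\CC$.

\subsection{Bounded elements}

\begin{lemma}\label{count}
\begin{enumerate}
\item If $\theta^\nu=\theta$, there are at most $\theta$ types of $\nu$-tuples over a set of size $\theta$.
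\item Suppose a $1$-type over a subset of $F(I)$ of size $\leq\nu$ has more than $2^\nu$ realizations in $F(I)$. Then for some $i<j$ in $I$ it has at least as many realizations as there are points of $I$ between $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{pf}
(1) The parameters and any $\theta^+$ tuples lie in a model isomorphic to $F(\rho)$ for some cardinal $\rho$. There are at most $\theta^\nu$ patterns of $\nu$-tuples over a set of $\theta$ ordinals.

(2) Two distinct realizations $t(\bar x)$ and $t(\bar y)$ have the same pattern over a support of the parameters. We can pass from $\bar x$ to $\bar y$ within this pattern by changing one coordinate at a time, going through their coordinatewise maximum. Some single change, between $i$ and $j$ say, alters the value of $t$. By indiscernibility, all choices of that coordinate between $i$ and $j$ give distinct realizations.
\end{pf}

So a $1$-type over a set $C$ of size $\leq\nu$ has either at most $2^\nu$ realizations in $\CC$ or a proper class of them. In the first case we say that the type and its realizations are \emph{bounded} over $C$. At most $2^\nu$ elements are bounded over $C$.

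\begin{lemma}\label{stretch}
Let $M\prec N\prec\CC$ with $|M|\geq h(\nu)$, and let $E\subseteq\CC$ have size $\leq\nu$. Suppose we are given at most $\nu$ equivalences $b_\xi\equiv_Mb'_\xi$ between tuples from $E$. For any fixed point $\kappa>\nu$ there are $M'\prec N'\prec\CC$, both of size $\kappa$, such that:
\begin{enumerate}
\item $M'\cap E=M\cap E$ and $N'\cap E=N\cap E$;
\item each finite tuple from $M'$ has the same type over $E$ as one from $M$, and each element of $N'\setminus M'$ has the same type over $E$ as one of $N\setminus M$;
\item $b_\xi\equiv_Cb'_\xi$ for every $C\subseteq M'$ of size $<\kappa$.
\end{enumerate}
\end{lemma}

\begin{pf}
Choose $I\subseteq I'$ with $N\cup E\subseteq F(I)$, and embeddings $F(I)\to F(I')$ fixing $M$ and taking $b_\xi$ to $b'_\xi$. Stretch along $M$, naming $E$ and a support of it, and return to $\II$ over that support. Then (1) is clear, (2) holds because patterns are preserved, and (3) follows from Lemma~\ref{inv}.
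\end{pf}

\begin{cor}\label{novp}
Let $C\subseteq M\prec N\prec\CC$, with $|C|\leq\nu$ and $|M|\geq h(\nu)$.
\begin{enumerate}
\item $M$ contains every element that is bounded over $C$.
\item If $M\neq N$, every unbounded $1$-type $p$ over $C$ is realized in $N\setminus M$.
\item If $|M|>h(\nu)$, every such $p$ has $|M|$ realizations in $M$.
\end{enumerate}
\end{cor}

\begin{pf}
Fix a good $\kappa>\mu_0+\nu$.

(1) Suppose $c\notin M$. By Lemma~\ref{stretch}, there is a $\kappa$-saturated $M'\supseteq C$ omitting $c$. If $c$ were bounded, there would be an elementary map over $C$ taking the set $R$ of realizations of $\tp(c/C)$ into $M'$. Its image is all of $R$, since its inverse extends to an injection of $R$ into $R$. So $c\in M'$, a contradiction.

(2) Otherwise Lemma~\ref{stretch} gives a proper pair $M'\prec N'$ of size $\kappa$ with the same realizations of $p$. All extensions of $M'$ of size $\kappa$ are isomorphic over $C$. So we can iterate this pair $\kappa^+$ times, obtaining a model of size $\kappa^+$ with exactly $\kappa$ realizations of $p$. By categoricity, this model is isomorphic to $F(I)$ for a dense order $I$ whose intervals all have size $\kappa^+$. This contradicts Lemma~\ref{count}(2).

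(3) Otherwise a proper strong submodel of $M$ of size $\geq h(\nu)$ contains $C$ and all these realizations, contrary to (2).
\end{pf}

The corollary also holds inside any model whose size is at least a fixed point above $\nu$. For (2), choose $N_1\prec N$ of size $h(\nu)$ containing $C$ and a point of $N\setminus M$, with $N_1\cap M\prec M$ of the same size, and move $N_1$ into $\CC$. Parts (1) and (3) follow as before.

\section{Syntactic arguments}\label{syn}

\subsection{Schemes}

A \emph{$\nu_0$-scheme} $(G,D)$ is a $\nu_0$-blueprint $G$ with a set $D$ of terms. Write $D(L)\subseteq G(L)$ for the set of their values on increasing tuples from $L$. A scheme also comes with finitely many subsets of $D$, its \emph{faces}, each defining a strong submodel of every $G(L)$. When discussing a scheme we use $G(\II)$ as $\CC$, and $\nu\geq\nu_0$.

A \emph{cut} of $u\subseteq\II$ is a maximal convex subclass of $\II\setminus u$. If $|u|\leq\nu$, there are at most $2^\nu$ cuts.

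\begin{lemma}\label{cuts}
Let $|u|\leq\nu$ and $b,b'\subseteq G(u)$, and let $\Gamma$ be a collection of cuts of $u$. Let $W$ consist of an increasing sequence of length $h(2^\nu)$ in each cut of $\Gamma$, together with a set $V$ of at most $2^\nu$ points lying in none of these cuts. If $b\equiv_{D(W)}b'$, then $b\equiv_{D(V\cup Z)}b'$ for every set $Z$ of points lying in cuts of $\Gamma$.
\end{lemma}

\begin{pf}
We may assume $\Gamma$ is nonempty. Take an embedding $g:G(u\cup W)\to G(I)$, with $I\supseteq u\cup W$, that fixes $D(W)$ and sends $b$ to $b'$. Name $u\cup V$, add order preserving bijections between the sequences, and stretch along one of them. With a large enough index order, the stretched $W$ contains a copy of the relevant part of $Z$ in each cut. Return to $\II$ over $u\cup V$, sending these copies onto $Z$. The stretched $g$ fixes $D(V\cup Z)$, sends $b$ to $b'$, and has as large a domain as we wish. Apply Lemma~\ref{inv}.
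\end{pf}

An order is \emph{$\theta$-ample} if it is nonempty, has no endpoints, and has an increasing sequence of length $\theta$ between any two points. Sums of $\theta$-ample orders are $\theta$-ample. Each subset of size $\sigma\geq\theta$ of such an order lies in a $\theta$-ample suborder of size $\sigma$.

Let $L\subseteq\II$ be $h(2^\nu)$-ample and let $|u|\leq\nu$. Let $V$ consist of $L\cap u$ and those points that are the only member of $L$ in their cut of $u$. A \emph{core of $L$ over $u$} consists of $V$ and an increasing sequence in $L$ of length $h(2^\nu)$ from every other cut that meets $L$. A core has size $h(2^\nu)$.

Call a type over $D(W)$ \emph{determined} if it has only one extension to $D(W')$ for every $W'\supseteq W$.

\begin{cor}\label{core}
Let $W$ be a core of $L$ over $u$, and let $b,b'\subseteq G(u)$.
\begin{enumerate}
\item If $b\equiv_{D(W)}b'$, then $b\equiv_{D(L)}b'$.
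\item If $\tp(b/D(L))$ is determined, so is $\tp(b/D(W))$.
\end{enumerate}
\end{cor}

\begin{pf}
Part (1) is a case of the lemma. For (2), let $c\equiv_{D(W)}b$, and let $u'\supseteq u$ be a support of $c$ of size $\leq\nu$. The cofinality of $h(2^\nu)$ exceeds $\nu$, so each of the sequences in $W$ has a tail inside one cut of $u'$. Apply the lemma to these cuts. It gives $c\equiv_{D(L^*)}b$ for an order $L^*$ isomorphic to $L$ over $u$. The type of $b$ over $D(L^*)$ is determined, so $c$ and $b$ have the same type over every $D(W')$.
\end{pf}

\subsection{Chains of blueprints}

\begin{definition}
A \emph{natural placement} of $(G,D)$ is a triple $(A,T,e)$. Here $A$ is a linear order, $T$ is a blueprint, and $e$ assigns to each linear order $Z$ an injection
\[e_Z:D(A+Z)\to T(Z)\]
that is an embedding on each face. These maps must commute with the maps induced by order embeddings $Z\to Z'$. The scheme is \emph{rigid} if every natural placement that is elementary on $D(\emptyset)$ has all its maps $e_Z$ elementary.
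\end{definition}

Suppose the maps $e_Z$ are elementary, and regard $A+Z$ as a subset of $\II$. There is an elementary $j:T(Z)\to\CC$ with $je_Z$ the identity. For $c\subseteq T(\emptyset)$ put
\[q_c(Z)=\tp\bigl(j(c)/D(A+Z)\bigr).\]
This does not depend on $j$. We say that $(A',T',e')$ \emph{extends} $(A,T,e)$ if $A'$ is an end extension of $A$, $T\leq T'$, and $e_Z\subseteq e'_Z$ for all $Z$.

For the next lemma fix $\sigma\geq h(h(2^{\nu_0}))$. A tuple is \emph{short} if it is a $\nu$-tuple for some $\nu\geq\nu_0$ with $h(h(2^\nu))\leq\sigma$. Fix also an $h(\sigma)^+$-saturated dense order $X$ without endpoints of size $2^{h(\sigma)}$, and a $\sigma$-ample $B\subseteq X$ of size $\sigma$.

\begin{lemma}\label{key}
Let $(G,D)$ be a rigid $\nu_0$-scheme. There is a continuous chain $\langle(A_\xi,T_\xi,e^\xi):\xi<\sigma^+\rangle$ of elementary natural placements, where $A_\xi$ is $\sigma$-ample of size $\sigma$ and $T_\xi$ is a $\sigma$-blueprint, such that the following hold for a club of $\delta$.
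\begin{enumerate}
\item $A_{\delta+1}=A_\delta+B$, $T_{\delta+1}(Z)=T_\delta(B+Z)$, and $e^{\delta+1}_Z=e^\delta_{B+Z}$.
\item For every short $c\subseteq T_\delta(\emptyset)$ and every $\sigma$-ample $Y$, each realization of $q_c(X)$ realizes $q_c(Y+X)$. These types are computed at stage $\delta$.
\end{enumerate}
Alternatively, given an element $c\in G(\emptyset)$ that lies in no $D(Z)$, we can replace (2) by
\begin{enumerate}
\item[$2'$.] $c$ is not in the range of any $e^\delta_Z$, and for every $\sigma$-ample $Y$, each realization of $q_c(X)$ outside $D(A_\delta+Y+X)$ realizes $q_c(Y+X)$.
\end{enumerate}
\end{lemma}

\begin{pf}
Start with any suitable $A_0$, with $T_0(Z)=G(A_0+Z)$, and with the inclusion maps. Take unions at limits. Every extension of this first placement is elementary on $D(\emptyset)$, and hence elementary by rigidity.

Suppose we have reached $(A,T,e)$. If it satisfies (2), continue as in (1). Otherwise take a short $\nu$-tuple $c$, an order $Y$, and a realization $c'$ of $q_c(X)$ that does not realize $q_c(Y+X)$. By Corollary~\ref{core}(1), the disagreement occurs over $D(W+Z_0)$ for some $W\subseteq A$ and $Z_0\subseteq Y+X$ of size at most $h(2^\nu)$.

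Choose a copy $Z_1\subseteq X$ of $Z_0$. By indiscernibility in $T(Y+X)$, the type $q_c(Y+X)$ says the same about $D(W+Z_0)$ as about $D(W+Z_1)$. The tuple $c'$ agrees with this type on the second set but not on the first. So, with corresponding enumerations,
\begin{equation}\label{split}
\bigl(c',D(W+Z_0)\bigr)\not\equiv\bigl(c',D(W+Z_1)\bigr).
\end{equation}

We now make (\ref{split}) permanent. Choose a $\sigma$-ample $B'\subseteq Y+X$ of size $\sigma$ containing $Z_0\cup Z_1$, and $U\subseteq X$ of size $h(\sigma)$ above $B'$. Since $c'$ realizes $q_c(X)$, there is an elementary $j':T(X)\to\CC$ with $j'e_X$ the identity and $j'(c)=c'$. Identify $T(U)$ with its image, and take $N\prec\CC$ containing both $T(U)$ and $G(A+B'+U)$. Stretch $N$ along the skeleton of $T(U)$. In doing so, keep the Skolem functions of $T$, and add a function symbol for each $G$-term with parameters from $A+B'$. This gives a $\sigma$-blueprint $T'\geq T$ and natural embeddings $G(A+B'+Z)\to T'(Z)$. Let $e'_Z$ be their restrictions to $D(A+B'+Z)$. They extend the maps $e_Z$, because $j'e_U$ is the identity. The next placement is $(A+B',T',e')$.

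The model $T'(\emptyset)\prec N$ has size $\sigma\geq h(h(2^\nu))$. So by $(*)$, at this and every later stage,
\begin{equation}\label{perm}
\bigl(c,e'_\emptyset D(W+Z_0)\bigr)\quad\text{and}\quad\bigl(c,e'_\emptyset D(W+Z_1)\bigr)\quad\text{have different types.}
\end{equation}

Now let $(A,T,e)$ be the union of all $\sigma^+$ stages. It too is elementary, so there is an elementary $j:T(\emptyset)\to\CC$ with $je_\emptyset$ the identity. Choose a finite support for each element in the range of $j$. For a club of $\delta$, every point in the support of an element of $jT_\delta(\emptyset)$ lies either above all of $A$ or below some point of $A_\delta$. Suppose (2) failed at such a $\delta$. The sets $Z_0,Z_1$ chosen there lie in $A\setminus A_\delta$, so they lie in the same cut of $W$ and the support of $j(c)$. The images under $j$ of the two tuples in (\ref{perm}) then have the same pattern, a contradiction. Thus (2), and so (1), holds on this club.

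For $(2')$, run the same construction with only the given $c$, and only with realizations $c'\notin D(A+Y+X)$. Stretching and unions then keep $c$ outside the ranges, and the last paragraph is unchanged.
\end{pf}

An unbounded $1$-type is \emph{minimal} if it has only one unbounded extension to each larger set.

\begin{cor}\label{minexist}
There is a minimal type over a set of size $<\kappa^*$.
\end{cor}

\begin{pf}
Let $G(Z)=F(Z+1)$ and $D(Z)=F(Z)$, with $D$ as the only face. This scheme is rigid because embeddings preserve types. Let $c$ be the last point of the skeleton, which lies in no $D(Z)$ by indiscernibility. Apply $(2')$ with $\sigma=h(h(2^\lambda))$, and let $p=q_c(X)$ at a stage $\delta$ in the club. Its domain has size $2^{h(\sigma)}<\kappa^*$.

For arbitrarily large $Y$, the type $p$ is realized outside $F(A_\delta+Y+X)$. So it is unbounded by Corollary~\ref{novp}(1). Given two unbounded extensions to the same set, use Lemma~\ref{largegood} to move that set into some $F(A_\delta+Y+X)$ over the domain of $p$. Both extensions are realized outside this model, so they are equal by $(2')$.
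\end{pf}

\section{Systems of models}\label{sys}

Fix a minimal type $p$ over a set $C_*$. In this section $\kappa>|C_*|$ is good, \emph{small} means of size $<\kappa$, and a \emph{$\kappa$-model} is a model of size $\kappa$. Ambient models $N,N'$ have size $\geq\kappa$. Each has a distinguished copy of $C_*$, which exists by saturation. The $\kappa$-models we consider contain this copy, and maps respect it.

\subsection{Isolation}

Let $D\subseteq N$. A small tuple $c$ is \emph{isolated over $D$ by $C$} if $C\subseteq D$ is small and $\tp(c/C)$ has only one extension to each small $C'$ with $C\subseteq C'\subseteq D$. Subtuples of isolated tuples are isolated. A model is \emph{atomic over $D$} if all its small tuples are isolated over $D$. A model containing $D$ is \emph{tight over $D$} if each of its realizations of $p$ is bounded over a small subset of $D$.

\begin{lemma}\label{iso}
\begin{enumerate}
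\item Let $c$ be isolated over $D$ by $C$. If $f:D\to N'$ and $g:C\cup c\to N'$ are $\kappa$-elementary and agree on $C$, then $f\cup g$ is a $\kappa$-elementary map.
\item If $M$ is atomic over $D$ and $P$ is atomic over $D\cup M$, then $P$ is atomic over $D$.
\item Let $P\supseteq D$ be the union of an increasing sequence $\langle b_k:k<\omega\rangle$ of small sets isolated over $D$, with $b_k\prec P$ for $k>0$. Then every $\kappa$-elementary $f:D\cup b_0\to N'$ extends to an embedding of $P$. If $|P|=\kappa$ and $N'$ is tight over $fD$, this embedding is onto.
\item If $D$ contains a $\kappa$-model and $P\supseteq D$ is atomic over $D$, then $P$ is tight over $D$.
\end{enumerate}
\end{lemma}

\begin{pf}
(1) For small $d\subseteq D$, work in $\CC$ and choose $c'$ with $c'Cd\equiv g(c)f(C)f(d)$. Then $c'\equiv_Cc$, so $c'\equiv_{Cd}c$. Types record equalities, so $f\cup g$ is also well defined.

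(2) Let $b$ be isolated over $D\cup M$ by $C\cup c$, where $C\subseteq D$ and $c\subseteq M$. Enlarge $C$ so that it isolates $c$ over $D$. Suppose $b'c'\equiv_Cbc$ and $d\subseteq D$ is small. Then $c'\equiv_{Cd}c$, so $b'c'\equiv_{Cd}b''c$ for some $b''$. Now $b''\equiv_{Cc}b$ gives $b''c\equiv_{Cd}bc$. Thus $C$ isolates $bc$.

(3) Suppose $f$ has been extended to $D\cup b_k$, and let $C$ isolate $b_{k+1}$. By saturation, extend $f\restriction(C\cup b_k)$ to $C\cup b_{k+1}$, and apply (1). The final map is an increasing union of embeddings. In the tight case its image contains all realizations of $p$ in $N'$ by Corollary~\ref{novp}(1), and so equals $N'$ by Corollary~\ref{novp}(2).

(4) Let $c$ realize $p$ and be isolated by $C\supseteq C_*$. Some $c'\in D$ realizes $p$ and is unbounded over $C$. If $c$ were unbounded over $C$, then $c\equiv_Cc'$. This type would have two extensions to $Cc'$, one realized by $c'$ and one not.
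\end{pf}

\subsection{Boundaries}

We identify $n$ with $\{0,\dots,n-1\}$ and write $a_u$ for $\{a_i:i\in u\}$.

\begin{definition}
For $n\geq1$, an \emph{$n$-boundary} in $N$ consists of realizations $a_i$ of $p$, for $i<n$, and $\kappa$-models $M_u\prec N$, for $u\subsetneq n$, such that:
\begin{enumerate}
\item $M_v\subseteq M_u$ if $v\subseteq u$, and $a_i\in M_u$ if and only if $i\in u$;
\item for $u\neq\emptyset$, $M_u$ is atomic over $\partial_u=a_u\cup\bigcup_{v\subsetneq u}M_v$.
\end{enumerate}
We write $\partial$ both for the boundary and for the set $\partial_n$. A \emph{top} of $\partial$ is a $\kappa$-model $M_n\prec N$ containing $\partial$ and atomic over it.
\end{definition}

Write $\partial\leq\partial'$ if two boundaries in $N$ have the same points $a_i$ and $M_u\subseteq M'_u$ for all $u$. A \emph{placement} of $\partial$ in $N'$ consists of embeddings $e_u:M_u\to N'$, increasing with $u$, and realizations $a_i'$ of $p$, such that $e_u(a_i)=a_i'$ for $i\in u$ and $a_i'\notin e_uM_u$ for $i\notin u$. An \emph{isomorphism} of boundaries is a placement carrying the models and points of one onto those of the other.

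\begin{theorem}\label{cubes}
For every good $\kappa>|C_*|$ and every $n\geq1$:
\begin{enumerate}
\item[$(R_n)$] Every placement of an $n$-boundary defines a $\kappa$-elementary map on it.
\item[$(H_n)$] Any two $n$-boundaries are isomorphic. If $\partial\leq\partial'$, the isomorphism can be chosen to fix any given small subset of $\partial$.
\item[$(P_n)$] Every $n$-boundary $\partial$ in $N$ has a top in $N$, and every $\kappa$-model $P\prec N$ tight over $\partial$ is a top. There is $\theta<\kappa$ such that each element of a top is isolated over $\partial$ by a set of size $\leq\theta$.
\end{enumerate}
\end{theorem}

We argue by induction on $n$, for all good cardinals at once. Note that $(R_n)$ and $(H_n)$ imply
\begin{enumerate}
\item[$(L_n)$] if $\partial\leq\partial'$ and $c$ is isolated over $\partial$ by $C$, then $c$ is isolated over $\partial'$ by $C$.
\end{enumerate}

For an $(m+1)$-boundary $\partial$ with $m\geq1$, put
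\[\partial^-=\langle M_u:u\subsetneq m\rangle,\qquad \partial^+=\langle M_{u\cup\{m\}}:u\subsetneq m\rangle,\]
both with the points $a_i$ for $i<m$. As a set, $\partial=M_m\cup\partial^+$.

\begin{claim}\label{upper}
Assume $(L_k)$ for $k\leq m$. Then $\partial^+$ is an $m$-boundary, and every top of $\partial$ is a top of $\partial^+$.
\end{claim}

\begin{pf}
We show by induction on nonempty $u\subseteq m$ that $M_{u\cup\{m\}}$ is atomic over $\partial_u^+$. The case $u=m$ refers to the top, if one is given. By induction $\partial^+_u$ is a boundary, and $\partial_u\leq\partial_u^+$. So $M_u$ is atomic over $\partial^+_u$ by $(L_{|u|})$. Also $M_{u\cup\{m\}}$ is atomic over $\partial_{u\cup\{m\}}=M_u\cup\partial_u^+$. Apply Lemma~\ref{iso}(2).
\end{pf}

\begin{pf}[Proof of $(R_n)$]
For $n=1$, the points $a_0$ and $a_0'$ are unbounded over the small subsets of $M_\emptyset$ and $e_\emptyset M_\emptyset$, respectively. The result follows from the minimality of $p$.

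Let $n=m+1$. The placement is $\kappa$-elementary on $\partial^+$ by $(R_m)$, and on $M_m$ because it is an embedding there. By $(L_m)$, each small tuple from $M_m$ is isolated over $\partial^+$ by a subset of $\partial^-$. The two maps agree on $\partial^-$, so Lemma~\ref{iso}(1) applies.
\end{pf}

\begin{pf}[Proof of $(H_n)$]
Let $\partial\leq\partial'$ and let $C\subseteq\partial$ be small, with $C_*\subseteq C$. Working from larger $u$ to smaller, choose small sets $C_u$ with $C\cap M_u\subseteq C_u\subseteq M_u$, so that for $u\neq\emptyset$ the set $C_u$ is isolated over $\partial_u$ by a subset of $a_u\cup\bigcup_{v\subsetneq u}C_v$.

Now work upward to define compatible isomorphisms $g_u:M_u\to M'_u$ fixing $C_u$. A back and forth gives $g_\emptyset$. For $u\neq\emptyset$, the earlier maps and the identity on $a_u$ give a $\kappa$-elementary bijection $\partial_u\to\partial'_u$, by $(R_{|u|})$. By Lemma~\ref{iso}(1) we can add the identity on $C_u$. By Lemma~\ref{iso}(3) and (4), the result extends to $g_u$.

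For arbitrary boundaries, start with any isomorphism $g_\emptyset$ respecting $C_*$, send $a_i$ to $a'_i$, and omit the sets $C_u$.
\end{pf}

\begin{pf}[Proof of $(P_n)$]
\emph{Step 1: a rigid scheme.} By $(P_k)$ for $k<n$ and the proof of Lemma~\ref{iso}(4), there is $\theta_0<\kappa$, with $\theta_0\geq|C_*|$, such that for $\emptyset\neq u\subsetneq n$ each realization of $p$ in $M_u$ is bounded over at most $\theta_0$ elements of $\partial_u$. Add $\theta_0$ unary functions listing such elements. Stretch $N$ and its submodels $M_u$ along $M_\emptyset$, naming $C_*$, the $a_i$, and $\nu_0=h(\theta_0)$ elements of $M_\emptyset$. We get a $\nu_0$-blueprint $G$ and strong submodels $M_u(L)\prec G(L)$. Let $D(L)$ consist of these faces and the points $a_i$.

By $(*)$, each realization of $p$ in $M_u(L)$ is still bounded over the elements listed for it. So if $\kappa'\geq\kappa$ is good and $|L|=\kappa'$, then $D(L)$ is an $n$-boundary at $\kappa'$. This follows by induction on $|u|$ from $(P_{|u|})$ at $\kappa'$.

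Consider a natural placement that is elementary on $D(\emptyset)$. For $|Z|=\kappa'$ large and good, $e_Z$ is a placement of the boundary $D(A+Z)$. By $(R_n)$ it is $\kappa'$-elementary. Since $\kappa'$ can be taken arbitrarily large, the scheme is rigid.

\emph{Step 2: isolation.} Apply Lemma~\ref{key} with $\sigma=\kappa$, so that all small tuples are short. Let $\delta$ be in the club, and let $c\subseteq T_\delta(\emptyset)$ be a $\nu$-tuple, where $\nu_0\leq\nu<\kappa$.

The type $q_c(X)$ is determined. Indeed, given $L\supseteq A_\delta+X$, take a good $\kappa'>|L|$ and a $\kappa$-ample $Y$ of size $\kappa'$ between $A_\delta$ and $X$. The type has only one extension to $D(A_\delta+Y+X)$. By $(L_n)$ at $\kappa'$, applied to $D(A_\delta+Y+X)\leq D(L\cup Y)$, it has only one extension to $D(L)$.

Next, $q_c(X)$ has a realization with a support $u$ of size $\leq\nu$ such that $X$ lies in a single cut of $u$. To see this, realize $q_c(X')$, where $X'$ is a sum of $\nu^+$ copies of $X$. One of the copies lies in a single cut of the support, and we rename it $X$. There is now a core $W$ of $A_\delta+X$ over $u$ with $W\subseteq A_\delta+B$. By Corollary~\ref{core}(2), the restriction of $q_c(X)$ to $D(W)$ is determined. By Lemma~\ref{key}(1), we conclude:
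\begin{quote}
for every $\gamma>\delta$, the tuple $c$ is isolated over $e^\gamma_\emptyset D(A_\gamma)$ by a set of size at most $h(2^\nu)$.
\end{quote}

\emph{Step 3: tops.} For a limit point $\gamma$ of the club, let $Q_\gamma=T_\gamma(\emptyset)$ and $\partial^\gamma=e^\gamma_\emptyset D(A_\gamma)$. Then $\partial^\gamma$ is an $n$-boundary in the $\kappa$-model $Q_\gamma$. Each element of $Q_\gamma$ is isolated over $\partial^\gamma$ by a set of size at most $\theta=h(2^{\nu_0})$. So $Q_\gamma$ is tight over $\partial^\gamma$, by the proof of Lemma~\ref{iso}(4).

Fix such a $\gamma$ of cofinality $\omega$. Then $Q_\gamma$ is the union of an $\omega$-chain of small strong submodels, each contained in $T_\delta(\emptyset)$ for some $\delta<\gamma$ in the club, and so each isolated over $\partial^\gamma$. By $(R_n)$ and Lemma~\ref{iso}(3), any isomorphism of $\partial^\gamma$ with a boundary in a model $N'$ extends to an embedding $Q_\gamma\to N'$. It is onto if $N'$ is tight over that boundary.

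Given $\nu<\kappa$, apply this and $(H_n)$ to $N'=Q_{\gamma'}$, where $\gamma'$ has cofinality $\nu^+$. By Step 2, every $\nu$-tuple from $Q_{\gamma'}$ is isolated over $\partial^{\gamma'}$. Hence the same holds for $Q_\gamma$ over $\partial^\gamma$. Thus $Q_\gamma$ is a top of $\partial^\gamma$. Its image in $N$ is a top of $\partial$. Finally, any $\kappa$-model tight over $\partial$, in particular any top, is such an image. This proves $(P_n)$ and the theorem.
\end{pf}

\subsection{The structure theorem}

A \emph{system} in $N$ indexed by a set $\Omega$ consists of points $a_i$, for $i\in\Omega$, and $\kappa$-models $M_s\prec N$, for finite $s\subseteq\Omega$. We require that for $s\neq\emptyset$ the models $\langle M_t:t\subsetneq s\rangle$ and the points $a_s$ form a boundary with top $M_s$. The union of a system is a strong submodel of $N$ of size $\kappa+|\Omega|$.

\begin{lemma}\label{sysfacts}
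In a system, let $i\in s$ and $t=s\setminus\{i\}$.
\begin{enumerate}
\item If $M'\prec N$ is a $\kappa$-model containing $M_t$ but not $a_i$, then $M_s\cap M'=M_t$.
\item $M_s\cap M_r=M_{s\cap r}$ for every finite $r$.
\item $M_s$ is atomic over $M_\emptyset\cup a_s$.
\end{enumerate}
\end{lemma}

\begin{pf}
By repeated use of Claim~\ref{upper}, $M_s$ is a top of the $1$-boundary $(M_t,a_i)$.

(1) Let $x\in M_s\cap M'$. By $(L_1)$, it is isolated over $M'\cup\{a_i\}$ by some $C\subseteq M_t\cup\{a_i\}$. Since $x\in M'$, it is the only realization of $\tp(x/C)$. By $(H_1)$ this type is realized in $M_t$.

(2) If $i\in s\setminus r$, then (1) with $M'=M_{t\cup r}$ gives $M_s\cap M_r\subseteq M_t$. Now use induction on $|s|$.

(3) By induction, a small $c\subseteq M_t$ is isolated over $M_\emptyset\cup a_t$ by some $C\supseteq C_*\cup a_t$. For small $d\subseteq M_\emptyset$, the point $a_i$ is unbounded over $Cd$, so it has the same type over $Cd$ as an element of $M_\emptyset$. Hence $\tp(c/C)$ has only one extension to $Cda_i$. So $M_t$ is atomic over $M_\emptyset\cup a_s$, and Lemma~\ref{iso}(2) applies.
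\end{pf}

\begin{lemma}\label{sysext}
\begin{enumerate}
\item If $a\in N$ realizes $p$ and is outside the union of a system in $N$, then the system extends to one with $a$ as its only new point.
\item Given two systems indexed by $\Omega$, an isomorphism between their restrictions to $\Omega_0\subseteq\Omega$ extends to an isomorphism of the systems, and so of their unions.
\end{enumerate}
\end{lemma}

\begin{pf}
(1) Give $a$ the index $*$, and choose the tops $M_{s\cup\{*\}}$ by induction on $|s|$, using Theorem~\ref{cubes}. To see that we have a boundary at each step, we need only check that $a_i\notin M_{t\cup\{*\}}$ for $i\in\Omega\setminus t$. This is Lemma~\ref{sysfacts}(1), applied to the system indexed by $t\cup\{*\}$ and to $M'=M_{t\cup\{i\}}$.

(2) Define the isomorphism on the remaining models $M_s$ by induction on $|s|$, using $(R_{|s|})$ and Lemma~\ref{iso}(3) and (4).
\end{pf}

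\begin{theorem}\label{structure}
$\bK$ is categorical in every cardinal $\geq\kappa$, and $\bK_{\geq\kappa}$ has disjoint amalgamation, joint embedding, and no maximal models.
\end{theorem}

\begin{pf}
By Corollary~\ref{novp}(2) and Lemma~\ref{sysext}(1), every system in $N$ extends to one whose union is $N$. If $|N|>\kappa$, its index set has size $|N|$. All $\kappa$-models are isomorphic over $C_*$, so Lemma~\ref{sysext}(2) gives categoricity. Each model of size $\mu\geq\kappa$ is therefore isomorphic to $F(\mu)$. This gives joint embedding and arbitrarily large extensions.

Let $M\prec N_1,N_2$, and choose $N\succ M$ larger than both. Take a system with union $M$, and extend it to systems with unions $N_1$, $N_2$ and $N$. Send the new indices for $N_1$ and $N_2$ injectively to disjoint sets of new indices for $N$. Lemma~\ref{sysext}(2) embeds $N_1$ and $N_2$ in $N$ over $M$. By Lemma~\ref{sysfacts}(2), the images meet exactly in $M$.
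\end{pf}

We need one more consequence. Let $C\supseteq C_*$. A well-ordered sequence $J$ of realizations of $p$ is \emph{independent over $(C;E)$} if each $a\in J$ is unbounded over $C\cup S$, for every finite set $S$ of elements of $E$ and predecessors of $a$. If $E$ is empty, we say \emph{independent over $C$}. By minimality, finite sequences of the same length that are independent over $C$ have the same type over $C$.

\begin{cor}\label{indgood}
Let $M\prec\CC$ be a $\kappa$-model containing $C_*$. If two small sequences of the same length are independent over every small $C$ with $C_*\subseteq C\subseteq M$, then they have the same type over every such $C$.
\end{cor}

\begin{pf}
In a large submodel of $\CC$, build a system with $M_\emptyset=M$ whose points are the entries of the first sequence, adding them in order. This is possible because each $M_s$ is tight over $M\cup a_s$, by Lemmas~\ref{sysfacts}(3) and \ref{iso}(4), and so omits all later entries. Do the same for the second sequence. The two systems are isomorphic over $M$, and an isomorphism between their unions is $\kappa$-elementary.
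\end{pf}

\section{The first fixed point}\label{down}

It remains to prove that $\kappa^*$ is good. Morley's method does not do this directly, since it preserves the omission of types of finite tuples but not of infinite ones. We will realize an infinite tuple by capturing, in $\omega$ steps, all realizations of a minimal type in a model around it. Fix a good $\kappa_1>\kappa^*+\mu_0$, at which Section~\ref{sys} applies.

\subsection{Finding a minimal type}

We do not yet know that a model of size $\kappa^*$ contains a copy of the parameters from Corollary~\ref{minexist}. The following is a substitute.

\begin{lemma}\label{mininside}
If $|N|\geq\kappa^*$, there is a minimal type over a subset of $N$ of size $<\kappa^*$.
\end{lemma}

\begin{pf}
Let $p$ be a minimal type over a set of size at most $\nu<\kappa^*$, and put $\theta=(2^\nu)^+$. Take $M\prec N$ of size $h(\theta)$ and move it elementarily into $\CC$, say $M\prec F(I)$. A \emph{conjugate} of $p$ is its image under an elementary map.

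First, some conjugate of $p$ has $\theta$ realizations in $M$. Well-order $M$, and stretch $M\prec F(I)$ along it with index order $\kappa_1$. The stretched $M$ is $\kappa_1$-saturated, so it contains a conjugate of the parameters and $\theta$ realizations of the corresponding type. As $\theta$ is regular and uncountable, we may assume that each realization is a term in at most $n$ of the new indiscernibles, for a fixed $n$. The indiscernibles used form a well-order of type $<\theta^+$. Map them increasingly into a set $U'\subseteq M$ of size $\theta^+$ given by Fact~\ref{morley}(2) for $2n$-tuples, and evaluate the same terms there. We get a sequence in $M$ in which each pair has the same $F$-pattern as the corresponding pair of realizations. The pattern of a sequence is determined by the patterns of its pairs, so the two sequences have the same type. By the extension property, there is a conjugate $p_1$ of $p$, over some $C_1\subseteq\CC$, with a set $J\subseteq M$ of $\theta$ realizations.

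Let $q$ be the restriction to $M$ of the unbounded extension of $p_1$ to $M\cup C_1$. We claim that $q$ is minimal. It suffices to show that if $c$ realizes $q$ and is unbounded over $M\cup C_1$, then $c$ realizes $p_1$.

For $\xi<\theta$, choose distinct realizations $c_\xi$ of $\tp(c/M\cup C_1)$, and distinct $a_\xi$ realizing both $q$ and $p_1$. Apply Lemma~\ref{stretch} to the equivalences $a_\xi\equiv_Mc_\xi$, with $J\subseteq E$, to get $M'\supseteq J$ of size $\kappa_1$. By saturation there is $C_2\subseteq M'$ with $C_2\equiv_JC_1$. Let $p_2$ be the corresponding conjugate of $p_1$.

At most $2^\nu$ elements are bounded over $C_1C_2$. So some element of $J$ is unbounded over $C_1C_2$, and it realizes both $p_1$ and $p_2$. Thus these two minimal types have the same unbounded extension to $C_1C_2$. Choose $\xi$ with $a_\xi$ and $c_\xi$ both unbounded over $C_1C_2$. Then $a_\xi$ realizes $p_2$, and so does $c_\xi$ because $a_\xi\equiv_{C_2}c_\xi$. Hence $c_\xi$, and therefore $c$, realizes $p_1$.
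\end{pf}

\subsection{Independent sequences}

Let $p$ be any minimal type over a set $C_*\subseteq\CC$ of size $<\kappa^*$. Put
\[\sigma_0=h(2^\lambda)+|C_*|,\qquad\theta=2^{\sigma_0}.\]

\begin{lemma}\label{indone}
Let $C_*\subseteq M_0\prec\CC$ with $|M_0|\geq h(\theta)$. Any two sequences of length $\theta$ that are independent over $M_0$ have the same type.
\end{lemma}

\begin{pf}
Take $N\succ M_0$ in $\CC$ containing both sequences. For each entry $a$ and finite set $S$ of its predecessors, choose $a'\notin N$ with $aS\equiv_{M_0}a'S$. Apply Lemma~\ref{stretch} to these $\theta$ equivalences, with $C_*\subseteq E$, to get $M'\prec N'$ of size $\kappa_1$. Let $C\subseteq M'$ have size $<\kappa_1$. Since $a'\notin N'$, it is unbounded over $C\cup S$, and hence so is $a$. Now apply Corollary~\ref{indgood} to $M'$.
\end{pf}

\begin{lemma}\label{indtwo}
Let $C_*\subseteq M_0\prec M\prec\CC$, where $h(\theta)\leq|M_0|=\sigma<\kappa^*$ and $|M|\geq h(\sigma)$. If $J$ and $J'$ have the same length $<\sigma^+$ and are independent over $(M_0;M)$, then they have the same type over every subset of $M$ of size $\sigma$.
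\end{lemma}

\begin{pf}
Apply Lemma~\ref{stretch} to $M$, with $E$ containing $M_0$, $J$, $J'$ and the given subset. We get $M'$ of size $\kappa_1$. By clause (2) of that lemma, $J$ and $J'$ are independent over $(M_0;M')$. By Corollary~\ref{indgood}, it suffices to show that a finite sequence $\bar a$ independent over $(M_0;M')$ is independent over every $C$ of size $<\kappa_1$ with $C_*\subseteq C\subseteq M'$.

Suppose this fails for $C$. We may assume $|C|\leq\sigma_0$. Indeed, by categoricity $M'\cong F(L)$ for a $\kappa_1$-ample $L$. Under this isomorphism $C$ lies in $F(L_0)$ for an $h(2^\lambda)$-ample $L_0$ of size $<\kappa_1$. Transfer $\bar a$ elementarily to $\CC$ over $F(L_0)$. Its type over $F(L_0)$ differs from that of an independent tuple. By Corollary~\ref{core}(1), with $D=G=F$, the two types differ over a subset of size $h(2^\lambda)$. Add $C_*$ to that subset.

For each $S\subseteq\theta$, use the saturation of $M'$ to choose tuples $\bar a_\xi\subseteq M'$, for $\xi<\theta$, of the same length as $\bar a$. Let $E_\xi=M_0\cup C\cup\bigcup_{\eta<\xi}\bar a_\eta$. If $\xi\in S$, let $\bar a_\xi$ realize $\tp(\bar a/E_\xi)$. Otherwise let $\bar a_\xi$ be independent over $E_\xi$.

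The concatenation $J_S$ is independent over $M_0$, so all the sequences $J_S$ have the same type by Lemma~\ref{indone}. But $\bar a_\xi$ is independent over $C$ exactly when $\xi\notin S$. Moving each $J_S$ to one fixed sequence, we obtain $2^\theta$ types of $\sigma_0$-tuples over a set of size $\theta=\theta^{\sigma_0}$. This contradicts Lemma~\ref{count}(1).
\end{pf}

\subsection{Saturation}

\begin{theorem}\label{firstgood}
The cardinal $\kappa^*$ is good.
\end{theorem}

\begin{pf}
It has cofinality $\omega$. Let $|N|\geq\kappa^*$, let $C\subseteq N$ and $b\subseteq\CC$ have size at most $\nu<\kappa^*$, and let $f:C\to\CC$ be elementary. By Lemma~\ref{mininside}, after enlarging $C$ and $\nu$ we may assume there is a minimal type $p$ over some $C_*\subseteq fC$. With $\theta$ as above, put $\sigma=h(\theta+\nu)<\kappa^*$.

We construct increasing sequences of models $M_k\prec N$ and $Q_k\prec\CC$, all of size $\sigma$, and increasing elementary maps $f_k:M_k\to\CC$ extending $f$, such that
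\begin{enumerate}
\item $b\cup f_kM_k\subseteq Q_k$; and
\item every realization of $p$ in $Q_k$ belongs to $f_{k+1}M_{k+1}$.
\end{enumerate}
Only the choice of $f_{k+1}$ needs an argument. Choose $M_k\prec M^+\prec M^{++}\prec N$ with $|M^+|=h(\sigma)$ and $|M^{++}|=h(h(\sigma))$. Extend $f_k$ to an elementary $g:M^{++}\to\CC$.

Go through the realizations of $p$ in $Q_k$ in some well-order, keeping each one that can be added to a sequence independent over $(f_kM_k;gM^+)$. Call the resulting sequence $J$. Each discarded element is bounded over $f_kM_k\cup J$ and finitely many elements of $gM^+$. So there is a set $E$ of size $\sigma$, with $M_k\subseteq E\subseteq M^+$, such that every realization of $p$ in $Q_k$ is bounded over $gE\cup J$.

By Corollary~\ref{novp}(3), $gM^{++}$ has more than $2^{h(\sigma)}$ realizations of $p$. It therefore contains a sequence $J'$ of the same length as $J$ that is independent over $gM^+$. By Lemma~\ref{indtwo}, $J'\equiv_{gE}J$. Hence there is an elementary $g':M^{++}\to\CC$ that agrees with $g$ on $E$ and has $J$ in its range. By Corollary~\ref{novp}(1), its range contains every realization of $p$ in $Q_k$. Let $M_{k+1}\prec M^{++}$ have size $\sigma$ and contain $E$ and the preimages of these realizations. Set $f_{k+1}=g'\restriction M_{k+1}$.

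Now take unions. The map $f_\omega$ is an embedding, and $f_\omega M_\omega\prec Q_\omega$ have the same realizations of $p$. By Corollary~\ref{novp}(2) they are equal, so $b$ is in the range of $f_\omega$. Since $\sigma\geq h(\nu)$, the restriction of $f_\omega$ to $C\cup f_\omega^{-1}(b)$ is elementary by $(*)$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{main}]
By Corollary~\ref{minexist} and Theorem~\ref{firstgood}, Theorem~\ref{structure} applies with $\kappa=\kappa^*$.
\end{pf}

\section{The remaining gap}

{\bf Categoricity:} Let $c(\lambda)$ be the least cardinal such that every eventually categorical AEC with L\"owenheim-Skolem number $\lambda$ is categorical in all cardinals $\geq c(\lambda)$. Theorem~\ref{main} gives
\[c(\lambda)\leq\sup_{n<\omega}h^n(\lambda),\]
where $h^n$ is the $n$th iterate of $h$. By \cite{OA2}, CH implies $c(\aleph_0)>h(\aleph_0)$. So under CH the gap for the downward half of Shelah's conjecture, at $\lambda=\aleph_0$, lies between one application of $h$ and $\omega$ applications. Our argument starts from categoricity on a tail, and it gives no bound on the cardinal $\Lambda$ in the hypothesis of Corollary~\ref{maincor}.

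\medskip\noindent
{\bf Amalgamation:} For eventually categorical classes, disjoint amalgamation and joint embedding hold from $\kappa^*$ on, with no assumption on smaller models. Categoricity makes a real difference here. Boney and Souldatos \cite{BS} give an AEC with countable L\"owenheim-Skolem number in which joint embedding holds cofinally often below the first measurable cardinal, fails cofinally often below it, and holds everywhere above it.

\begin{question}
\begin{enumerate}
\item Is there a fixed $n$ with $c(\lambda)\leq h^n(\lambda)$ for all $\lambda$?
\item Is it consistent that $c(\aleph_0)\leq h(\aleph_0)$?
\item Does categoricity in $\kappa^*$ alone imply the conclusions of Theorem~\ref{main}?
\end{enumerate}
\end{question}

\end{document}
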